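# Cup products need many vertices: sphere theorems beyond the Brehm–Kühnel bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brehm and Kühnel proved in 1987 that a combinatorial $d$-manifold with fewer than $3d/2+3$ vertices is a sphere. We show that for manifolds with torsion-free homology the true threshold is $2d-O(\log d)$. If $d\ge 32$ is a power of two, we show that the smallest $d$-manifold that is not a mod 2 homology sphere has exactly $2d+3$ vertices. We determine the minimum number of vertices of $S^k\times S^l$ up to a logarithmic error, and exactly when $\binom{k+l}{k}$ is odd. All of these results follow from a lower bound for arbitrary simplicial complexes with a nonzero cup product.

## 1. Introduction

How small can a triangulated closed $d$-manifold be if it is not a sphere? Basak and Sarkar [4] answered this in dimension four, with size measured by $g_2$. They showed that a homology 4-manifold with $g_2\le5$ is a sphere, which is sharp because of the 9-vertex $\mathbb{CP}^2$. We treat all dimensions, with size measured by the number $n$ of vertices, or equivalently by $g_1=n-d-2$.

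### Previous results

* Brehm and Kühnel [5] proved that a combinatorial $d$-manifold other than a sphere has $n\ge 3\lceil d/2\rceil+3$. This is attained for $d=2,3,4,5,6,8$ (see [15]) and for $d=16$ [9]. They also proved $n\ge 2d+3$ when $d\ge3$ and the manifold is not simply connected. Novik [16] obtained related bounds in terms of Betti numbers.
* Kühnel [14] constructed an $S^{d-1}$-bundle over $S^1$ with $2d+3$ vertices for every $d\ge2$.
* For $k\le l$, a triangulation of $S^k\times S^l$ needs at least $k+2l+4$ vertices [5]. Klee and Novik [13] constructed one with $2k+2l+4$ vertices. The minimum was known for $S^1\times S^l$ [3, 6, 14] and for $S^2\times S^2$, $S^2\times S^3$ and $S^3\times S^3$ (see [15]).
* A complex with a nonzero product of classes of degrees $1\le k\le l$ has at least $k+2l+3$ vertices, and at least $k+2l+4$ if $k<l$ [10].

For $k=l=d/2$ these lower bounds are all $3d/2+O(1)$. To my knowledge the coefficient $3/2$ had not been improved, even for $S^k\times S^k$.

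### New results

All manifolds in the statements are closed.

**Theorem A.** *A combinatorial $d$-manifold with torsion-free integral homology and fewer than $2d-22\log_2 d$ vertices is a PL sphere.*

This is optimal up to the logarithmic term, since $S^1\times S^{d-1}$ has a triangulation with $2d+4$ vertices.

The next result makes no assumption on torsion. Let $v(d)$ be the least number of vertices of a simplicial $\mathbb F_2$-homology $d$-manifold that is not an $\mathbb F_2$-homology sphere.

**Theorem B.** *For $d\ge2$,*
$$d+3+2^{\lfloor\log_2(d-1)\rfloor}\le v(d)\le 2d+3 .$$
*If $d\ge32$ is a power of two, then $v(d)=2d+3$.*

In particular $v(d)\in\{2d+2,\,2d+3\}$ when $d=2^j+1$.

The *Hopf–Stiefel number* $r\circ s$ is the least $m$ such that $(a+b)^m\in(a^r,b^s)$ in $\mathbb F_2[a,b]$. The definition gives three facts:

* $\max(r,s)\le r\circ s\le r+s-1$.
* $r\circ s=r+s-1$ if $\binom{r+s-2}{r-1}$ is odd.
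* $r\circ s\ge2^j$ if $2^j\le r+s-1$, because $(a+b)^{2^j-1}$ contains every monomial of its degree.

**Theorem C.** *Let $k,l\ge1$ and $d=k+l$. The least number $n$ of vertices in a triangulation of $S^k\times S^l$ satisfies*
$$\max\{\,d+3+(k+1)\circ(l+1),\ \ 2d-22\log_2d\,\}\le n\le 2d+4.$$
*In particular, the Klee–Novik triangulation is vertex-minimal whenever $\binom{k+l}k$ is odd.*

The first lower bound equals the minimum in all the previously known cases listed above. Lutz [15] asked whether $S^2\times S^4$ can be triangulated with 14 vertices, and $S^3\times S^4$ with 15. By Theorem C the minima are 16 and 18.

The underlying theorem does not require a manifold. Its hypotheses are homotopy invariant, so it also bounds the covering type studied in [10].

**Theorem D.** *Let $K$ be a simplicial complex with $n$ vertices. Let $x\in H^k(K;\mathbb F_2)$ and $y\in H^l(K;\mathbb F_2)$, with $k,l\ge1$ and $xy\ne0$. Put $d=k+l$.*

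*(a) We have $n\ge d+3+k\circ l$.*

*(b) If $Sq^ix=0$ and $Sq^iy=0$ for all $i>0$, then $n\ge d+3+(k+1)\circ(l+1)$.*

*(c) If $H_*(K;\mathbb Z)$ has no 2-torsion, then $n\ge 2d-22\log_2d$.*

**Deduction of Theorems A–C.** Theorem C follows from (b), (c) and [13].

A disconnected homology $d$-manifold has at least $2d+4$ vertices. A connected one that is not an $\mathbb F_2$-homology sphere has classes $x,y$ as in Theorem D, by Poincaré duality. Thus (a) and [14] give the inequalities in Theorem B. Its last assertion is proved in Section 3.

By (c), a manifold as in Theorem A is an $\mathbb F_2$-homology sphere. Having no torsion, it is an integral homology sphere. The inequality $d+2\le n<2d-22\log_2d$ forces $d\ge6$, and the manifold is simply connected by [5]. The PL Poincaré theorem in dimensions at least six now proves Theorem A. ∎

### Method

The deleted product of $K$, modulo its involution, is a subspace of $\mathbb{RP}^{n-2}$. We apply a non-embedding criterion to this subspace, rather than to $K$. The criterion forces certain equivariant classes on $K\times K$ to be supported on the diagonal, and the cup product shows that they cannot be.

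The tools are classical. The criterion adapts one of Thom [19], and the analysis near the diagonal follows ideas of Haefliger [11]. Part (c) uses Quillen's formula for power operations in complex cobordism [17]. The use of complex-oriented theories at height two to strengthen the Hopf–Stiefel condition comes from the work of Astey [2] and Davis [7] on immersions of projective spaces.

## 2. The deleted product

In Sections 2 and 3, coefficients are in $\mathbb F_2$. The total square $Sq=\sum Sq^i$ is a ring automorphism of cohomology, completed with respect to degree when necessary. We write $Sq^{-1}$ for its inverse. Evaluation on a homology class uses only the component of the matching degree.

Let $K$ be a subcomplex of the standard simplex in $\mathbb R^n$. We allow some vertices of the simplex to be unused, so $n$ may be increased at will. Put $N=n-2$.

The group $G=\mathbb Z/2$ acts on $K\times K$ by exchanging the factors, and $\Delta$ denotes the diagonal. On a Borel construction, or on the quotient of a free $G$-space, $L$ denotes the associated real line bundle and $t=w_1(L)$.

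The *deleted product* is
$$F=\{(p,q)\in K\times K:\ p\text{ and }q\text{ have disjoint supports}\}.$$
It is an equivariant deformation retract of $K\times K\setminus\Delta$: gradually subtract the coordinatewise minimum of $p$ and $q$ from both points, and rescale. The map $(p,q)\mapsto p-q$ embeds $F$ equivariantly in the $N$-sphere
$$\mathbb S=\Big\{z\in\mathbb R^n:\ \sum z_i=0,\ \sum|z_i|=2\Big\}$$
with its antipodal action. Hence
$$\bar F:=F/G\subset\mathbb{RP}^N .$$

Fix an invariant open neighbourhood $O$ of $\Delta$ and a $G$-invariant map $\rho:O\to K$ with $\rho(p,p)=p$. To obtain $\rho$, take the midpoint and apply a neighbourhood retraction onto $K$. For small $O$, the map $\rho$ is non-equivariantly homotopic to the first projection.

We will use Wu's formula for $\mathbb{RP}^m$ in the form
$$[t^m]\,f=[t^m]\,\big(Sq(f)\,(1+t)^{-m-1}\big),\qquad f\in\mathbb F_2[[t]],\tag{1}$$
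where $[t^m]$ extracts the coefficient of $t^m$. Indeed, for $f=t^{m-e}$ with $0\le e\le m$ the right side is $\binom{2e}e$, which is odd only for $e=0$.

**Lemma 1.** *Let $A\subset\mathbb{RP}^N$ be a compact polyhedron, $\alpha\in H^p(A)$ and $m\ge p$. Let $\Theta$ be the degree $m$ component of $Sq^{-1}((1+t)^{N+1}\alpha)$.*

* *If $2m-p>N$, then $\Theta=0$.*
* *If $2m-p=N$, then $\Theta=0$ or $t^m=t^{m-p}\alpha$.*

*Proof.* Replace $A$ by an open regular neighbourhood $U$. By Poincaré duality, $\Theta$ is determined by the numbers $\int\Theta u$ for $u\in H_c^{N-m}(U)$. Extending compactly supported classes by zero to $\mathbb{RP}^N$ and applying (1) gives
$$\int\Theta u=\int\alpha\,Sq^{m-p}u.$$
This vanishes if $m-p>N-m$.

If $m-p=N-m$, then $Sq^{m-p}u=u^2$. The extension of $u$ to $\mathbb{RP}^N$ is $(\int t^mu)\,t^{m-p}$, so
$$\int\Theta u=\Big(\int t^mu\Big)\Big(\int t^{m-p}\alpha u\Big)\qquad\text{for all }u.$$
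If a nonzero linear form over $\mathbb F_2$ is the pointwise product of two linear forms, then all three forms are equal. This proves the second assertion. ∎

Applying Lemma 1 to a set slightly larger than $\bar F$ gives sharper constants.

**Lemma 2.** *Suppose that $\dim K\le d$ and that $K$ is not the whole simplex. Let $\eta\in H^p(\bar F)$, and let $q>d$ with $q\ge p$. Let $\theta$ be the degree $q$ component of $Sq^{-1}((1+t)^N\eta)$.*

* *If $2q-p\ge N$, then $\theta=0$.*
* *If $2q-p=N-1$, then $\theta=0$ or $t^q=t^{q-p}\eta$.*

*Proof.* Write $z\in\mathbb S$ as $z^+-z^-$, the difference of its positive and negative parts. Put $K^\pm=\{z\in\mathbb S:z^\pm\in K\}$. These are subcomplexes of the polytopal sphere $\mathbb S$. They are exchanged by $G$, and $K^+\cap K^-=F$.

The fibres of the map $K^+\to K$, $z\mapsto z^+$, are nonempty simplices. By the Vietoris–Begle theorem, $H^q(K^+)\cong H^q(K)=0$.

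Let $A=(K^+\cup K^-)/G\subset\mathbb{RP}^N$. Form the double mapping cylinder
$$J=K^+\cup(F\times[-1,1])\cup K^-,$$
with $G$ also reversing the interval. The projection $J/G\to A$ is a homotopy equivalence. The space $J/G$ contains a copy of $K^+$, and collapsing this copy gives the Thom space of $L$ over $\bar F$.

The Thom isomorphism therefore yields an $\mathbb F_2[t]$-linear map $T:H^*(\bar F)\to H^{*+1}(A)$ with
$$T(1)=t,\qquad Sq\,T(w)=T\big((1+t)\,Sq\,w\big).$$
It is injective on $H^q(\bar F)$ because $H^q(K^+)=0$. The second identity shows that $T(\theta)$ is the degree $q+1$ component of $Sq^{-1}((1+t)^{N+1}T(\eta))$. Now apply Lemma 1 with $\alpha=T(\eta)$ and $m=q+1$. ∎

For a Borel cohomology class $\omega\in H_G^*(K\times K)$, let $\omega^0\in H^*(K\times K)$ be its underlying class. Let $\omega^\Delta\in H^*(K)$ be obtained by restricting to $H^*_G(\Delta)=H^*(K)[t]$ and setting $t=1$.

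We recall the standard description of $H_G^*(K\times K)$; see [11, 18]. It is spanned by transfers $\operatorname{tr}(w\times w')$ and classes $t^jP(w)$, where $P(w)$ is the external square. The transfer has underlying class $w\times w'+w'\times w$ and vanishes on $\Delta$. The external square satisfies
$$P(w)^0=w\times w,\qquad P(w)|_\Delta=\sum_it^{\deg w-i}\,Sq^iw .$$

Given $\mu\in H_d(K)$, define the linear form
$$\phi(w)=\langle Sq^{-1}w,\mu\rangle,\qquad w\in H^*(K).$$

**Lemma 3.** *If $x\in H^k(K)$ and $\theta\in H_G^{2d-k}(K\times K)$ restricts to zero in $H^*(\bar F)$, then*
$$\langle(x\times1)\,\theta^0,\ \mu\times\mu\rangle=\phi(x\,\theta^\Delta).\tag{2}$$

*Proof.* Every $\omega\in H_G^{2d}(K\times K)$ satisfies
$$\langle\omega^0,\mu\times\mu\rangle=\phi(\omega^\Delta).$$
Indeed, both sides vanish on transfers. On $t^jP(w)$, both sides equal $\langle w,\mu\rangle$ if $j=0$ and vanish if $j>0$.

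By hypothesis, $\theta$ lifts to
$$H_G^*(K\times K,\ K\times K\setminus\Delta)\cong H_G^*(O,\ O\setminus\Delta).$$
Multiply a lift by $\rho^*x$, and let $\omega$ be the image of the product in $H^{2d}_G(K\times K)$. Then $\omega^0=(x\times1)\theta^0$ and $\omega^\Delta=x\,\theta^\Delta$, which gives (2). ∎

## 3. The Hopf–Stiefel bounds

**Proposition 4.** *Let $x\in H^k(K)$, $y\in H^l(K)$ and $\mu\in H_d(K)$ satisfy $\langle xy,\mu\rangle=1$, where $k,l\ge1$ and $d=k+l$. Put $s=n-d-3$. The following hold modulo 2.*

1. *If $0\le i<k$ and $s-i<l$, then $\binom si=0$.*
2. *If $s<d$, then $\binom sk=\phi(y)$.*
3. *If $s=d$, then $\binom sk=\phi(y)$ or $\phi(x)=1$.*
4. *If $s<d$ and $y'\in H^{l'}(K)$ with $0<l'<l$, then $\phi(y')=\phi(y)\,\langle x\,Sq^{-1}y',\mu\rangle$.*

*Proof.* The class $\mu$ lifts to the $d$-skeleton, so we may assume $\dim K\le d$. Since $K$ has nonzero reduced homology, it is not a simplex. Put $q=d+l$, and note that $N=d+s+1$.

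For $0\le i\le k$, let $\eta=t^{k-i}P(y)$. Its degree $p$ satisfies
$$2q-p-N=l-1-(s-i).\tag{3}$$
Let $\theta$ be the degree $q$ component of $Sq^{-1}((1+t)^N\eta)$. We compute both sides of (2) for this class.

On the diagonal, work modulo the ideal $H^{>l}(K)[t]$, which is preserved by the Steenrod squares. There $P(y)\equiv t^ly$ and $Sq^{-1}y\equiv y$. By (1),
$$[t^d]\,Sq^{-1}\big((1+t)^Nt^{d-i}\big)=[t^d]\,(1+t)^{s}\,t^{d-i}=\binom si .$$
Thus $\theta^\Delta$ equals $\binom siy$ plus terms of degree greater than $l$. The right side of (2) is therefore $\binom si$.

If $i<k$, then $\theta^0=0$ and the left side of (2) vanishes. If $i=k$, then $\theta^0$ is the degree $q$ component of $Sq^{-1}y\times Sq^{-1}y$, and the left side is
$$\langle x\,Sq^{-1}y,\mu\rangle\,\phi(y)=\phi(y).$$

When $s-i<l$, Lemma 2 and (3) show that $\theta$ vanishes on $\bar F$. Lemma 3 now gives parts 1 and 2.

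For part 3, take $s=d$ and $i=k$, so that $2q-p=N-1$. If $\theta$ vanishes on $\bar F$, we again get $\binom sk=\phi(y)$. Otherwise Lemma 2 shows that $t^{d+l}+t^kP(y)$ vanishes on $\bar F$. Applying Lemma 3 to this class gives
$$0=\phi\big(x(1+Sq\,y)\big)=\phi(x)+1 .$$

For part 4, define $\theta$ in the same way from $\eta=\operatorname{tr}(y\times y')$. Now $2q-p=2d+l-l'\ge N$, so $\theta$ vanishes on $\bar F$. Also $\theta^\Delta=0$. Equation (2) becomes
$$\phi(y')+\langle x\,Sq^{-1}y',\mu\rangle\,\phi(y)=0.\qquad∎$$

**Proof of Theorem D(a) and (b).** Choose $\mu$ with $\langle xy,\mu\rangle=1$. Part 1 with $i=0$ shows that $s\ge l$. Part 1 then says exactly that $(a+b)^s\in(a^k,b^l)$, which proves (a).

In case (b) we have $\phi(x)=\phi(y)=0$. We must show that $\binom si$ is even whenever $i\le k$ and $s-i\le l$. Part 1 applies when both inequalities are strict. Part 2, or part 2 with $x$ and $y$ exchanged, applies when exactly one is an equality. Part 3 applies when both are equalities. Hence $s\ge(k+1)\circ(l+1)$. ∎

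**End of the proof of Theorem B.** Let $d\ge2$ be a power of two. Suppose that $K$ is an $\mathbb F_2$-homology $d$-manifold with at most $2d+2$ vertices that is not an $\mathbb F_2$-homology sphere. Then $K$ is connected. We show that $d\le16$.

Take $n=2d+2$, and let $\mu$ be the fundamental class. Then $s=d-1$, so $\binom sk$ is odd for $0<k<d$. By Poincaré duality and Proposition 4(2), $\phi(y)=1$ for every nonzero $y\in H^l(K)$ with $0<l<d$. Since $\phi$ is linear, each of these groups has dimension at most one.

Let $i_1<\dots<i_r<i_{r+1}=d$ be the positive degrees with nonzero cohomology, and let $e_1,\dots,e_{r+1}$ be the generators. Here $r\ge1$. Proposition 4(4), together with $\phi(e_h)=1$, gives
$$Sq^{-1}e_h=e_h+e_{h+1}+\dots+e_{r+1}.$$
Consequently
$$Sq\,e_h=e_h+e_{h+1}\qquad(1\le h\le r).$$
Put $\delta_h=i_{h+1}-i_h$. Each $\delta_h$ is a power of two, because $Sq^\delta$ is decomposable when $\delta$ is not a power of two.

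For $h<r$ we have $Sq^{\delta_{h+1}}Sq^{\delta_h}e_h\ne0$. If $\delta_{h+1}<2\delta_h$, the Adem relation expresses this composite as a sum of operations
$$Sq^{\delta_h+\delta_{h+1}-c}\,Sq^c\qquad(0\le c<\delta_h),$$
all of which kill $e_h$. Hence $\delta_1<\delta_2<\dots<\delta_r$.

Poincaré duality gives $\delta_r=i_1$, and also $\delta_1=\delta_{r-1}$ when $r\ge2$. Therefore $r\le2$. If $r=2$, then $d=2\delta_2+\delta_1$ is a sum of two distinct powers of two, which is impossible.

So $r=1$, and $H^*(K)=\mathbb F_2[e_1]/(e_1^3)$ with $\deg e_1=d/2$. By Adams's theorem [1], a space can have this cohomology ring only if $d/2\in\{1,2,4,8\}$. ∎

## 4. The bound $2d-O(\log d)$

We now prove Theorem D(c) by carrying out a similar argument in complex cobordism.

### 4.1. Standard facts

**Gysin maps** [17, §1]. A smooth map is *complex oriented* if its stable normal bundle has a given complex structure. Proper complex-oriented maps $f$ have Gysin maps $f_!$ in $MU$ and in every complex-oriented theory. Gysin maps are functorial and satisfy the projection formula. If a complex-oriented map and a cohomology class extend over a compact manifold $Y$, then the pushforward from $\partial Y$ is zero.

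For a compact smooth manifold $Q$, every class in $MU^k(Q)$ is represented by a complex-oriented map $(Y,\partial Y)\to(Q,\partial Q)$ of codimension $k$, with $Y$ compact. A representative may be prescribed over any union of components of $\partial Q$.

**Power operations** [8; 17, §2]. There is a natural external square
$$MU^{2i}(X)\to MU_G^{4i}(X\times X),$$
with values in Borel cohomology. Its restriction to the diagonal is an operation $\mathcal P:MU^{2i}(X)\to MU^{4i}(BG\times X)$. The operation $\mathcal P$ is also defined on reduced groups and is multiplicative. On the Thom class of a complex bundle $\xi$ it satisfies
$$\mathcal P(\tau_\xi)=e(\xi\otimes L_{\mathbb C})\,\tau_\xi ,\tag{4}$$
where $e$ is the Euler class and $L_{\mathbb C}=L\otimes\mathbb C$.

If $\dim X\le2i$ and $i>0$, then $MU^{2i}(X)=H^{2i}(X;\mathbb Z)$. By Hopf's theorem, every class $w$ in this group is pulled back from the generator on $S^{2i}$. Thus (4) gives
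$$\mathcal P(w)=e(L_{\mathbb C})^i\,w\qquad(w\in MU^{2i}(X),\ \dim X\le2i).\tag{5}$$

**A theory of height two.** Let $E$ be the Morava $E$-theory of the height two Honda formal group over $\mathbb F_2$. It is complex oriented and even periodic, with $E^0=\mathbb Z_2[[u_1]]$. We use periodicity to place all even-degree classes in degree zero. Its 2-series is
$$[2](X)=X\psi(X),\qquad\psi(X)=2+\psi_1X+\psi_2X^2+\cdots .$$
Here $(2,\psi_1)$ is the maximal ideal of $E^0$, the coefficient $\psi_2$ lies in this ideal, and $\psi_3$ is a unit.

Let $B$ be a second copy of $BG$, with line bundle $L'$. Put
$$a=e(L'_{\mathbb C}),\qquad b=e(L_{\mathbb C}),\qquad c=e(L_{\mathbb C}\otimes L'_{\mathbb C}).$$
Since $b$ is its own formal inverse, $c$ is a unit multiple of $a-b$.

The ring $E^0(B)=E^0[[a]]/([2](a))$ is finite free over $E^0$ [12, §5]. The Künneth theorem and the Gysin sequence give
$$E^0(B\times\mathbb{RP}^m)=E^0[[a,b]]\big/\big([2](a),\ [2](b),\ b^{\lfloor m/2\rfloor+1}\big).\tag{6}$$

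### 4.2. A Hopf–Stiefel condition in mixed characteristic

Define
$$D=E^0[[a,b]]\Big/\Big(\psi(a),\ \frac{\psi(a)-\psi(b)}{a-b}\Big).$$
This is Drinfeld's ring of level-2 structures. We derive the properties we need directly.

The ring $E^0[[a,b]]$ is regular local with parameters $2,\psi_1,a,b$. Modulo the square of its maximal ideal, the two relations are $2$ and $\psi_1$. Hence $D$ is regular local with maximal ideal $\mathfrak m=(a,b)$ and associated graded ring $\mathbb F_2[a,b]$. Moreover $2,\psi_1,\psi_2\in\mathfrak m^2$.

The second relation gives $\psi_1\equiv a^2+ab+b^2\pmod{\mathfrak m^3}$. Substituting this into the first gives
$$2\equiv ab(a+b)\pmod{\mathfrak m^4}.\tag{7}$$
Also $[2](a)=[2](b)=0$ in $D$, so the ring (6) maps to $D/(b^{\lfloor m/2\rfloor+1})$.

**Lemma 5.** *Let $\lambda\ge1$ be an integer, and let $\alpha,\beta>2\lambda$ be integers with $\alpha+\beta<2^{\lambda+1}$. If $(a-b)^S\in(a^\alpha,b^\beta)$ in $D$, then $S>\alpha+\beta-11\lambda$.*

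*Proof.* Choose a power of two $q$ with $2\lambda<q\le4\lambda$. Let $i,j\ge0$ be the largest multiples of $q$ with $i+2\lambda<\alpha$ and $j+\lambda<\beta$. Then $i+j\ge\alpha+\beta-11\lambda$, so it suffices to show that $S>i+j$.

Suppose not. Then $(a-b)^{i+j}$ lies in the ideal $\mathfrak a=(a^{i+2\lambda+1},b^{j+\lambda+1})$. Discarding the monomials that lie in $\mathfrak a$, we get
$$\sum_{-\lambda\le h\le2\lambda}\pm\binom{i+j}{i+h}a^{i+h}b^{j-h}\in\mathfrak a,\tag{8}$$
where terms with a negative exponent are omitted.

Let $\kappa=\operatorname{ord}_2\binom{i+j}i$. By Kummer's theorem, $\kappa\le\lambda$. For $0<h<q$ with $h\le j$,
$$\operatorname{ord}_2\binom{i+j}{i+h}-\kappa=\operatorname{ord}_2\frac{j(j-1)\cdots(j-h+1)}{(i+1)\cdots(i+h)}=\operatorname{ord}_2j-\operatorname{ord}_2h>0,$$
because $q$ divides both $i$ and $j$. By symmetry, the coefficients with $h<0$ also have valuation greater than $\kappa$.

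By (7), the initial form of the element (8) in $\mathbb F_2[a,b]$ is therefore $a^ib^j\big(ab(a+b)\big)^\kappa$. This contains the monomial $a^{i+2\kappa}b^{j+\kappa}$.

On the other hand, $D/\mathfrak a$ has length $(i+2\lambda+1)(j+\lambda+1)$. So the initial ideal of $\mathfrak a$ is exactly the monomial ideal $(a^{i+2\lambda+1},b^{j+\lambda+1})$. This ideal does not contain $a^{i+2\kappa}b^{j+\kappa}$, a contradiction. ∎

### 4.3. Integrality

For a complex bundle $\xi$ over a finite complex $X$, put
$$\gamma(\xi)=a^{-\operatorname{rank}\xi}\,e(\xi\otimes L'_{\mathbb C})\in E^0(B\times X)[a^{-1}].$$
This depends only on the stable class of $\xi$. Call an element of $E^*(B\times X)[a^{-1}]$ *integral* if it comes from $E^*(B\times X)$.

The next lemma replaces Lemma 1. Its essential hypothesis is that $\eta$ is defined on the subspace $A$, and not merely on $Z$.

**Lemma 6.** *Let $A\subset\mathbb{RP}^N$ be a compact polyhedron and $\eta\in MU^*(A)$. Let $Z$ be a closed smooth manifold. Let $h:Z\to A$ be a map that is complex oriented as a map to $\mathbb{RP}^N$, with stable normal bundle $\nu_h$. Then*
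$$a^{\lceil(N-\dim Z)/2\rceil}\ h_!\big(h^*\eta\cdot\gamma(\nu_h)\big)\in E^*(B\times\mathbb{RP}^N)[a^{-1}]$$
*is integral.*

*Proof.* Choose a compact smooth neighbourhood $U$ of $A$ over which $\eta$ extends. Let $U^+$ be the one-point compactification of its interior. After a small homotopy, lift $h$ to a smooth embedding $Z\subset\operatorname{int}U\times\mathbb R^m$ with complex normal bundle $\nu$. Let
$$\Pi:S^m\wedge U^+\to\operatorname{Th}(\nu)$$
be the collapse map, and put $m'=\lfloor m/2\rfloor$.

By the suspension isomorphism, $\Pi^*\tau_\nu=\tau_{\mathbb C^{m'}}\wedge u$ for an even-degree class $u$ on $S^{m-2m'}\wedge U^+$. Apply $\mathcal P$, using $B$ as the classifying space. By (4),
$$\Pi^*\big(e(\nu\otimes L'_{\mathbb C})\,\tau_\nu\big)=a^{m'}\,\tau_{\mathbb C^{m'}}\wedge\mathcal P(u).$$
Thus $h_!\,e(\nu\otimes L'_{\mathbb C})$ is divisible by $a^{m'}$ in $MU^*(B\times U,\ B\times\partial U)$.

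Multiply by $\eta$, extend by zero to $\mathbb{RP}^N$, and pass to $E$. The claim follows from the projection formula and the equality $\operatorname{rank}\nu-m'=\lceil(N-\dim Z)/2\rceil$. ∎

### 4.4. From a cup product to an ideal membership

**Proposition 7.** *Under the hypotheses of Theorem D(c), suppose that $n-d-1=2S$ is even. Then*
$$(a-b)^S\in\big(a^{\lfloor l/2\rfloor},\ b^{\lfloor k/2\rfloor}\big)\quad\text{in }D.$$

*Proof.* Note that $N=2S+d-1$, and that $S>0$ by Theorem D(a).

**Step 1: lifting the classes.** Since $H_*(K;\mathbb Z)$ has no 2-torsion, the 2-local Atiyah–Hirzebruch spectral sequences for $MU_*(K)$ and $MU^*(K)$ collapse. Hence these groups surject onto mod 2 homology and cohomology.

Lift $x$ and $y$ to $MU^*(K)$, keeping their names. Choose a closed stably complex $d$-manifold $W$ and a map $g:W\to K$ such that $\langle g^*(xy),[W]\rangle$ is odd.

Define $\eta\in MU_G^*(K\times K)$ as follows. If $l$ is even, let $\eta$ be the external square of $y$. If $l$ is odd, take the external square of $\iota\times y\in MU^{l+1}(S^1\times K)$, where $\iota$ generates $\widetilde{MU}^1(S^1)$. Restrict it to $S^1\times K\times K$, using the diagonal circle, and integrate over $S^1$.

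In both cases, (5) shows that for every map $X\to K$ from an $l$-dimensional complex, the pullback through the diagonal is
$$\eta|_{BG\times X}=\pm\,b^{\lceil l/2\rceil}\,y|_X.\tag{9}$$

**Step 2: a cobordism leaving the diagonal.** Choose an invariant smooth function $\chi:W\times W\to[0,1]$ that is $0$ near $(g\times g)^{-1}(\Delta)$ and $1$ outside $(g\times g)^{-1}(O)$. Let $\varepsilon\in(0,1)$ be a regular value.

From $\{\chi\le\varepsilon\}$ remove a small invariant open tubular neighbourhood of the diagonal of $W\times W$. The action on what remains is free. Its quotient $Q$ is a compact $2d$-manifold whose boundary has two parts:
$$\partial_0Q=\mathbb P(TW),\qquad\partial_1Q=\{\chi=\varepsilon\}/G.$$
Here $\mathbb P(TW)$ is the real projectivized tangent bundle.

The class $\eta$ pulls back to a class $\eta_Q$ on $Q$. The invariant map $\rho\circ(g\times g)$ pulls $x$ back to a class $x_Q$ on $Q$. On $\partial_0Q$, the class $x_Q$ is the pullback of $g^*x$ from $W$.

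On $\{\chi=\varepsilon\}$ the map $g\times g$ avoids $\Delta$. Retracting to $F$ gives a map $h_1:\partial_1Q\to\bar F\subset\mathbb{RP}^N$ with
$$\eta_Q|_{\partial_1Q}=h_1^*(\eta|_{\bar F}).$$
Choose a large $S'\ge S$ and put $N'=2S'+d-1$. Then $h_1$ extends to a map $H:Q\to\mathbb{RP}^{N'}$ classifying the double cover of $Q$.

**Step 3: complex orientations.** Write $TW\oplus\mathbb R^m\cong\xi$ with $\xi$ complex, so that $m\equiv d\pmod2$. The equivariant bundle $\xi\times\xi$ descends to a complex bundle $\Xi$ on $Q$, and
$$TQ\oplus\mathbb R^m\oplus mL\cong\Xi .$$
The stable bundle $\nu=(N+1)L-TQ$ therefore has the complex structure
$$\nu=\tfrac12(N+1+m)\,L_{\mathbb C}-\Xi.$$
Since $T\mathbb{RP}^N$ is stably $(N+1)L$, this orients $h_1$. The bundle $\nu+(S'-S)L_{\mathbb C}$ orients $H$ compatibly.

On a fibre $\mathbb{RP}^{d-1}$ of $\partial_0Q\to W$ we have $\Xi\cong\frac12(d+m)(\mathbb C\oplus L_{\mathbb C})$. So, stably,
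$$\nu|_{\mathbb{RP}^{d-1}}=S\,L_{\mathbb C}.\tag{10}$$

**Step 4: cutting down by $x$.** Represent $g^*x$ by a complex-oriented map $X\to W$, where $X$ is a closed $l$-manifold. Let $Z_0\to X$ be the pullback of the bundle $\mathbb P(TW)$. Then $Z_0\to\partial_0Q$ represents $x_Q|_{\partial_0Q}$.

Extend this to a representative $f:Y\to Q$ of $x_Q$. Then $\partial Y=Z_0\sqcup Z_1$, where $Z_1$ lies over $\partial_1Q$ and has dimension $d+l-1$. Put
$$\omega=f^*\eta_Q\cdot\gamma(\nu_f+f^*\nu).$$
By cobordism invariance,
$$I:=(Hf|_{Z_0})_!\,\omega=\pm(Hf|_{Z_1})_!\,\omega\quad\text{in }E^0(B\times\mathbb{RP}^{N'})[a^{-1}].$$

**Step 5: the end $Z_1$.** The map $h_1f:Z_1\to\bar F\subset\mathbb{RP}^N$ has stable normal bundle $\nu_f+f^*\nu$ and codimension $2S-l$. Apply Lemma 6 to it, and push forward to $\mathbb{RP}^{N'}$. This shows that
$$a^{S-\lfloor l/2\rfloor}\,I\ \text{ is integral.}\tag{11}$$

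**Step 6: the end $Z_0$.** The class $y|_X\in MU^l(X)=H^l(X;\mathbb Z)$ is a sum of signed point classes. Their number is odd, by the choice of $W$. By (9), the restriction of $f^*\eta_Q$ to $Z_0$ is $b^{\lceil l/2\rceil}$ times the sum of the classes of the corresponding fibres $\mathbb{RP}^{d-1}$.

On each fibre $\nu_f$ is trivial, because it is pulled back from $X$. By (10), the class $\gamma(\nu_f+f^*\nu)$ restricts there to $(c/a)^S$.

The map from a fibre to $\mathbb{RP}^{N'}$ is homotopic to the linear inclusion. With its standard orientation, this inclusion has Gysin class $b^{S'}$. Any other orientation changes the Thom class by a unit of $E^0(\mathbb{RP}^{d-1})$, and such a unit lifts to a unit of $E^0(\mathbb{RP}^{N'})$.

The ring $E^0(\mathbb{RP}^{N'})$ is local with residue field $\mathbb F_2$, so a sum of an odd number of units is a unit. Therefore
$$I=(\text{unit})\cdot b^{S'+\lceil l/2\rceil}\,(c/a)^S.\tag{12}$$

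**Step 7: comparison.** We have $\lfloor N'/2\rfloor+1=S'+\lceil d/2\rceil$. Using (6), pass to the ring $D/(b^{S'+\lceil d/2\rceil})$, in which $a$ is not a zero divisor. Then (11) and (12) give
$$b^{S'+\lceil l/2\rceil}\,c^S\in\big(a^{\lfloor l/2\rfloor},\ b^{S'+\lceil d/2\rceil}\big)\quad\text{in }D.$$
Since $a,b$ is a regular sequence, we may cancel $b^{S'+\lceil l/2\rceil}$. Finally, $\lceil d/2\rceil-\lceil l/2\rceil\ge\lfloor k/2\rfloor$, and $c$ is a unit multiple of $a-b$. ∎

**Proof of Theorem D(c).** Put $\lambda=\lfloor\log_2d\rfloor$, $\alpha=\lfloor l/2\rfloor$ and $\beta=\lfloor k/2\rfloor$.

If $\min(\alpha,\beta)\le2\lambda$, then $\max(k,l)\ge d-4\lambda-1$. Theorem D(a) gives $n\ge2d+2-4\lambda$, which suffices.

Otherwise, add one unused vertex if necessary so that Proposition 7 applies. The resulting $S$ satisfies $2S\le n-d$, where $n$ is the original number of vertices. By Lemma 5, $S\ge\alpha+\beta-11\lambda+1$. Since $2\alpha+2\beta\ge d-2$,
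$$n\ge d+2S\ge2d-22\lambda\ge 2d-22\log_2d.\qquad∎$$

## 5. What remains open

The method is 2-primary, so it gives no information about manifolds whose intermediate homology consists only of odd torsion. For manifolds with 2-torsion we have Theorem B, whose lower bound is close to $3d/2$ when $d$ is slightly below a power of two. Two questions are not settled here.

1. Is every combinatorial $d$-manifold with at most $(2-\varepsilon)d$ vertices a sphere, for fixed $\varepsilon>0$ and large $d$?
2. Does Theorem A have an analogue for $g_2$? Specifically, must a non-sphere with torsion-free homology satisfy $g_2\ge(\tfrac12-o(1))d^2$? Since $g_2\le\binom{g_1+1}2$, this would imply the asymptotic form of Theorem A.
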